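# Online Generalized Unrelated Machine Scheduling

Claude

*Autonomous unpublished manuscript*

## Abstract

In *generalized load balancing* (GLB), $n$ jobs are assigned to $m$ unrelated machines. Each machine measures its jobs by a symmetric monotone norm, and the objective is a symmetric monotone norm of the machine loads. Offline, this problem is exactly as hard to approximate as set cover, up to a constant factor. We show that this equivalence breaks when the jobs arrive online.

We give a randomized polynomial-time algorithm with competitive ratio $O(\log n\cdot(\log m\log\log m)^{3/2})$ for arbitrary inner and outer norms. We also prove a lower bound of $\log^{7/3-o(1)}n$ for $m=n$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The optimal exponent of the logarithm therefore lies between $7/3$ and $5/2$, while for online set cover it is $2$. For top-$k$ outer norms we obtain the optimal ratio $O(\log m\log n)$.

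## 1 Introduction

An instance of GLB has $m$ machines and $n$ jobs, and job $j$ has size $p_{ij}\in(0,\infty]$ on machine $i$. Machine $i$ has a symmetric monotone *inner norm* $\psi_i$ on $\mathbb R^n$. If it receives the job set $J$, its *load* is the $\psi_i$-norm of $(p_{ij})_{j\in J}$, padded with zeros. The cost of an assignment is $\phi(\mathsf{load})$, where the *outer norm* $\phi$ is a symmetric monotone norm on $\mathbb R^m$. We write $\mathsf{opt}$ for the minimum cost and assume that it is finite.

Deng, Li and Rabani [10] introduced the problem and gave an $O(\log n)$-approximation. Set cover is the case $\phi=\mathcal L_1$, $\psi_i=\mathcal L_\infty$, so their ratio is optimal. Offline, arbitrary symmetric norms thus cost only a constant factor more than set cover.

We study the online problem. The algorithm knows $m$ and $n$ and has value oracles for the norms. Each job reveals its sizes on arrival and must be assigned immediately and irrevocably. An algorithm is $\rho$-competitive if its expected cost is at most $\rho\cdot\mathsf{opt}$ on every fixed input.

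This model contains online makespan minimization [3], online set cover [2] and online load balancing under symmetric norms [14, 15]. For set cover, the best polynomial-time ratio is $\Theta(\log m\log n)$ [2, 16]. Kesselheim, Molinaro, Patton and Singla [13] gave the first polylogarithmic ratio for the general problem. To our knowledge, the best previous bounds for arbitrary symmetric norms are their $O(\log^2m\log^2n)$ and the lower bound inherited from set cover. In view of the offline result, one might expect the set cover bound to be the truth.

### 1.1 Our Contributions

Our first result is that the set cover bound cannot be achieved.

**Theorem 1.** *There is a constant $c>0$ for which the following hold, even when $m=n$ and every inner norm is $\mathcal L_\infty$.*

*(a) Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm for online GLB has competitive ratio at most $c\log^{7/3}n/(\log\log n)^{1/3}$ for all large $n$.*

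*(b) No randomized algorithm, whatever its running time, has competitive ratio at most $c\log^{4/3}n/(\log\log n)^{1/3}$ for all large $n$.*

In these instances each machine has a single finite job size. The theorem therefore applies to online set cover when the objective is a symmetric norm of the costs of the chosen sets.

Our second result is an algorithm that comes close to this bound. An *ordered norm* is a nonnegative combination of top-$k$ norms.

**Theorem 2.** *For arbitrary symmetric monotone inner norms, online GLB has a randomized algorithm with expected polynomial running time and competitive ratio*

*(a) $O(\log n\cdot(\log m\log\log m)^{3/2})$ for every symmetric monotone outer norm;*

*(b) $O(\log n\log m\log\log m)$ for every ordered outer norm;*

*(c) $O(\log n\log m)$ for every top-$k$ outer norm, including $\mathcal L_1$ and $\mathcal L_\infty$.*

The table gives the worst-case polynomial-time bounds for each class when $m=n$. Tildes hide powers of $\log\log n$.

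| Outer norms | Lower bound | Upper bound |
|---|---|---|
| Top-$k$ | $\Omega(\log^2n)$ [16] | $O(\log^2n)$ (Theorem 2) |
| Ordered | $\Omega(\log^2n)$ [16] | $\tilde O(\log^2n)$ (Theorem 2) |
| Symmetric monotone | $\tilde\Omega(\log^{7/3}n)$ (Theorem 1) | $\tilde O(\log^{5/2}n)$ (Theorem 2) |

We do not determine the exact exponent in the last row. A gap of $\log^{1/6+o(1)}n$ remains.

**Overview of our algorithm.** As in [13], we reduce the problem to $O(\log n)$ packing problems, each of which asks us to schedule a constant fraction of its jobs. The difficulty is that the shape of the optimal load vector is unknown. Offline one can try all shapes [10], but online the shape has to be learned.

We describe a shape by $O(\log m)$ *atoms*, each standing for "$r$ machines of load at most $\ell$". A greedy procedure finds a base set of atoms, of cost $\tilde O(\sqrt{\log m})\cdot\mathsf{opt}$, that contains all but $\tilde O(\sqrt{\log m})$ atoms of every possible shape.

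We then apply one online selection lemma twice. The inner application chooses machines for a single atom and loses $O(\log m)$. The outer application chooses atoms. There are only polylogarithmically many atoms, so it loses only $O(\log\log m)$.

**Overview of our lower bound.** On well-separated load scales, a symmetric norm can imitate a non-symmetric norm in about $\log m/\log\log m$ dimensions. We use a random tree code to design such a norm, under which an online algorithm makes $\log^{1/3-o(1)}m$ wrong choices between sets of scales. Each choice is posed as a disjunction of hard online set cover instances. A wrong choice then costs $\Omega(\log m\log n)$ times the optimum, and the two losses multiply.

### 1.2 Related Work

Offline, the classical makespan problem has a $2$-approximation [17]. Azar, Panigrahi and Vardi [6] recently showed that this is optimal in polynomial time under Almost-ETH. Chakrabarty and Swamy [9] initiated the study of general symmetric outer norms. Ayyadevara, Bansal and Prabhu [5] proved super-constant hardness for general inner norms with $\phi=\mathcal L_\infty$. Online load balancing with $\mathcal L_1$ inner norms and a symmetric outer norm is studied in [1, 14, 15].

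Several ingredients of our proofs have precedents.

- The reduction to repeated packing, with machines activated at random thresholds, is the approach of [13].
- Committing to a candidate with probability exponential in its past gain goes back to Awerbuch, Azar, Fiat and Leighton [4].
- The greedy base set adapts the $\sqrt n$ argument for online coloring of a known graph; see [7].
- The binary tree of set cover copies is Korman's [16], and tree codes are due to Schulman [20].
- Simulating a non-symmetric norm on separated scales is an idea from Banach space theory [18].

### 1.3 Organization

Section 2 collects standard facts. Section 3 proves Theorem 2 using the selection lemma, which is proved in Section 4. Section 5 proves Theorem 1.

## 2 Preliminaries

Logarithms are to base $2$, and we assume $m,n\ge16$. The vector $\mathbf 1_r$ has ones in its first $r$ coordinates and zeros elsewhere. For $u\ge0$, $\operatorname{Top}_k(u)$ is the sum of the $k$ largest entries of $u$. It is subadditive, and it is additive on non-increasing vectors.

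**Lemma 3** ([12]). *If $u,v\ge0$ and $\operatorname{Top}_k(u)\le K\operatorname{Top}_k(v)$ for all $k$, then $\phi(u)\le K\phi(v)$ for every symmetric monotone norm $\phi$.*

**Lemma 4** (Chernoff bound, e.g., [8]). *If $X$ is a sum of independent Bernoulli variables and $\nu\ge6\,\mathbb E X$, then $\Pr[X\ge\nu]\le2^{-\nu}$.*

**Lemma 5** ([11, 19]). *There is a constant $c_0>0$ for which the following problem is NP-hard. Given a set system $(U,\mathcal S)$ with $N=|U|+|\mathcal S|$ and an integer $k\le|\mathcal S|$, distinguish the case that $k$ sets cover $U$ from the case that every cover has at least $c_0k\log N$ sets.*

By the triangle inequality for the inner and outer norms, the cost of a union of partial assignments is at most the sum of their costs. We use this throughout.

## 3 The Online Algorithm

We scale $\phi$ so that $\phi(\mathbf 1_1)=1$. In Sections 3.1 and 3.2 we fix a guess $\Lambda>0$ for the optimum. Our cost bounds hold for every $\Lambda$, while our bounds on the number of scheduled jobs need $\mathsf{opt}\le\Lambda$.

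### 3.1 Atoms and Their Prices

Let $A=\lceil\log m\rceil$. For $a,b\in\{0,\dots,A\}$, put $\ell_a=2^{-a}\Lambda$ and $r_b=\min\{2^b,m\}$. An *atom* is a pair $\alpha=(a,b)$, and its vector is $v_\alpha=\ell_a\mathbf 1_{r_b}$. A job set *fits* $\alpha$ if it can be assigned to at most $r_b$ machines with load at most $\ell_a$ each.

A *profile* is a set $P=\{(a,b_a):0\le a\le A\}$ such that
$$b_0\le\dots\le b_A\qquad\text{and}\qquad\phi\Big(\sum_{\alpha\in P}v_\alpha\Big)\le12\Lambda .$$
There are at most $4^{A+1}=O(m^2)$ non-decreasing sequences $(b_a)$, so we can list all profiles. We discard every atom that belongs to no profile.

**Lemma 6.** *If $\mathsf{opt}\le\Lambda$, there is a profile $P$ such that every job set can be partitioned into sets $J_\alpha$, $\alpha\in P$, with $J_\alpha$ fitting $\alpha$.*

*Proof.* Let $o$ be the optimal load vector in non-increasing order. Its entries are at most $\Lambda$. For $a<A$ let $N_a$ be the number of entries larger than $\ell_a/2$, and let $N_A=m$. Choose the least $b_a$ with $r_{b_a}\ge N_a$.

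Summing a geometric series in each coordinate gives
$$\sum_a\ell_a\mathbf 1_{N_a}\le4o+\ell_A\mathbf 1_m ,$$
and the right side has norm at most $5\Lambda$. Since $r_{b_a}\le\max\{1,2N_a\}$, for every $k$ we have
$$\operatorname{Top}_k(\mathbf 1_{r_{b_a}})\le\operatorname{Top}_k(2\cdot\mathbf 1_{N_a}+\mathbf 1_1).$$
Lemma 3 now gives $\phi(\sum_av_{(a,b_a)})\le10\Lambda+2\Lambda$, so these atoms form a profile.

Associate each machine with the least $a<A$ for which its load exceeds $\ell_a/2$, or with $A$ if there is none. At most $N_a$ machines are associated with $a$, and each has load at most $\ell_a$. Partition the jobs according to their optimal machines. ∎

Next we replace the outer norm by linear prices on the atoms.

**Lemma 7.** *In polynomial time we can compute prices $c_\alpha\in[\frac1{2(A+1)},1]$ such that every profile has total price at most $1$ and, for all multiplicities $\mu_\alpha\ge0$,*
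$$\phi\Big(\sum_\alpha\mu_\alpha v_\alpha\Big)\le\chi\Lambda\Big(\max_\alpha\mu_\alpha+\sum_\alpha\mu_\alpha c_\alpha\Big).\tag{1}$$
*Here $\chi=O(\sqrt{A\log A})$ in general, and $\chi=24$ if $\phi$ is ordered.*

*Proof.* Every atom has $\phi(v_\alpha)\le12\Lambda$, because it belongs to a profile. Call an atom *light* if $\phi(v_\alpha)\le\Lambda/(A+1)^2$. For fixed $b$, the norm halves each time $a$ increases. Hence there is an integer $s=O(\sqrt{A\log A})$, $s\ge1$, such that at most $s^2$ atoms are not light.

Start with the set $B$ of light atoms. While some profile has more than $s$ atoms outside $B$, add that profile to $B$. This happens at most $s$ times, so at the end
$$\phi\Big(\sum_{\alpha\in B}v_\alpha\Big)\le(1+12s)\Lambda .$$
Set
$$c_\alpha=\frac1{2(A+1)}+\frac{\mathbf 1[\alpha\notin B]}{2s}.$$
A profile has $A+1$ atoms, of which at most $s$ are outside $B$, so its price is at most $1$.

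The atoms in $B$ contribute at most $(1+12s)\Lambda\max_\alpha\mu_\alpha$ to the left side of (1). Each other atom has $\phi(v_\alpha)\le24s\Lambda c_\alpha$. Thus (1) holds with $\chi=24s$.

An ordered norm is additive on non-increasing vectors. In that case we take $c_\alpha=\frac1{2(A+1)}+\frac{\phi(v_\alpha)}{24\Lambda}$. ∎

### 3.2 Scheduling a Constant Fraction of the Jobs

**Definition 8.** Let $0<\pi\le1$. A *$\pi$-packer* is an online procedure that gives each job it receives a *score* in $[0,1]$ and may *offer* a machine for it. The score is a deterministic function of the jobs received so far. The offer may be random, and it is made with probability at least $\pi$ times the score.

The offers of a packer need not be taken, and its behavior does not depend on whether they are. The next lemma combines several packers into one. We prove it in Section 4.

**Lemma 9** (Selection). *Let $E$ be a finite set of $\pi$-packers with independent coins, called members. Let $Q,\gamma>0$. Suppose that member $e$ has a quota $q_e>0$ and a cost $0\le c_e\le\min\{1,\gamma q_e\}$. Then there is a $(\pi/4)$-packer that forwards each job to some of the members, has polynomial overhead, and satisfies the following.*

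*(i) A member receives no further job once its total score reaches its quota.*

*(ii) Each offer is copied from a member, which we then call used. The used members always have total cost at most $3+8\gamma(Q+1)\ln(|E|+1)$.*

*(iii) Let $E^\star\subseteq E$, and let $J_e$, $e\in E^\star$, be disjoint subsets of the input with $|J_e|\ge q_e$. Suppose that each $e\in E^\star$ has total score at least $q_e$ on every sequence containing at least half of $J_e$. Then the total score is at least $\min\{Q,\frac16\sum_{e\in E^\star}q_e\}$.*

**Bins.** For a machine $i$, a level $\ell>0$ and a positive integer $q\le n$, the *bin* $(i,\ell,q)$ is the following $1$-packer. If $\psi_i(p_{ij}\mathbf 1_q)\le\ell$, it gives job $j$ score $1$ and offers machine $i$. Otherwise it gives score $0$ and makes no offer. By symmetry and monotonicity, any set of at most $q$ jobs of score $1$ has load at most $\ell$ on machine $i$.

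**Choosing machines.** Let $\mathcal H$ be a set of $O(\log m)$ levels with costs $c_\ell\in[\frac1{2m},1]$, and let $M\le n$ be a positive integer. We define the $\frac14$-packer $\mathsf{Pack}(\mathcal H,M)$ by Lemma 9. Its members are all bins $(i,\ell,q)$ such that $\ell\in\mathcal H$ and $q$ is an integer power of two with $\max\{1,c_\ell M/16\}\le q\le M$. Such a bin has quota $q$ and cost $c_\ell$. We take $\gamma=16/M$ and $Q=M/96$.

**Lemma 10.** *$\mathsf{Pack}(\mathcal H,M)$ has $O(\log m)$ bins for each machine and level, and its used bins have total cost $O(\log m)$. The jobs offered by a bin of level $\ell$ have load at most $\ell$.*

*Suppose that some $M$ jobs of its input can be assigned to a set $I$ of machines, where machine $i\in I$ has load at most $\ell(i)\in\mathcal H$ and $\sum_{i\in I}c_{\ell(i)}\le1$. Then its total score is at least $M/96$.*

*Proof.* The first part follows from the range of $q$ and Lemma 9(i) and (ii).

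For the second part, let $s_i$ be the number of jobs on machine $i\in I$. The machines with $s_i\ge c_{\ell(i)}M/2$ hold at least $M/2$ jobs. For each such machine, let $q_i$ be the largest power of two not exceeding $\lceil s_i/4\rceil$. Then $q_i\ge s_i/8\ge c_{\ell(i)}M/16$, so $(i,\ell(i),q_i)$ is a member.

Let $J_i$ consist of the $\lceil s_i/2\rceil$ smallest jobs on $i$. For each $j\in J_i$, at least $\lceil s_i/2\rceil\ge q_i$ jobs on $i$ have size at least $p_{ij}$. Hence $\psi_i(p_{ij}\mathbf 1_{q_i})\le\ell(i)$, and the bin gives $j$ score $1$. Any half of $J_i$ contains at least $\lceil s_i/4\rceil\ge q_i$ jobs. Lemma 9(iii) therefore applies, and $\sum_iq_i\ge M/16$. ∎

**Choosing atoms.** For an atom $\alpha=(a,b)$, write $\mathsf{Pack}(\alpha,M)$ for the packer above with the single level $\ell_a$ of cost $1/r_b$. It has total score at least $M/96$ whenever its input contains $M$ jobs that fit $\alpha$.

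Let $u$ be the load vector produced by any subset of its offers. By Lemma 10, the entries of $u$ are at most $O(\log m)\,\ell_a$, and their sum is at most $O(\log m)\,r_b\ell_a$. So for some $K=O(\log m)$,
$$\operatorname{Top}_k(u)\le K\operatorname{Top}_k(v_\alpha)\qquad\text{for all }k.\tag{2}$$

The next lemma is the packing guarantee that we need. Put $\delta=2^{-17}$.

**Lemma 11.** *For every positive integer $M\le n$ there is a randomized polynomial-time online procedure $\mathsf{Agent}(M)$ that assigns or declines each job and has the following properties.*

*(i) The jobs it assigns always have cost at most $\beta\Lambda$. Here $\beta=O(\chi\log m\log\log m)$, and $\beta=O(\log m)$ if $\phi$ is a top-$k$ norm.*

*(ii) If $\mathsf{opt}\le\Lambda$ and it receives $M$ jobs, it assigns at least $\delta M$ of them in expectation.*

*Proof.* We apply Lemma 9 a second time. The members are independent packers $\mathsf{Pack}(\alpha,M')$, one for each atom $\alpha$ and each power of two $M'$ with $\max\{1,c_\alpha M/8\}\le M'\le M$. Such a member has quota $M'/96$ and cost $c_\alpha$. We take $\gamma=768/M$ and $Q=M/4608$. The result is a $\frac1{16}$-packer, and the agent takes every offer that it makes.

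*The cost.* There are $O(\log A)$ members for each atom and $O(A^2\log A)$ members in all. Let $\mu_\alpha$ be the number of used members with atom $\alpha$. Then $\max_\alpha\mu_\alpha=O(\log A)$, and Lemma 9(ii) gives $\sum_\alpha\mu_\alpha c_\alpha=O(\log A)$.

Let $u$ be the agent's load vector. Summing (2) over the used members gives $\operatorname{Top}_k(u)\le K\operatorname{Top}_k(\sum_\alpha\mu_\alpha v_\alpha)$ for all $k$, because the vectors $v_\alpha$ are non-increasing. Lemma 3 and (1) yield $\phi(u)=O(K\chi\Lambda\log A)$.

*The number of assigned jobs.* Partition the $M$ jobs as in Lemma 6. The profile has price at most $1$, so the parts with $|J_\alpha|\ge c_\alpha M/2$ hold at least $M/2$ jobs. For each such part, let $M_\alpha$ be the largest power of two not exceeding $\lceil|J_\alpha|/2\rceil$. Then $M_\alpha\ge|J_\alpha|/4\ge c_\alpha M/8$, so $\mathsf{Pack}(\alpha,M_\alpha)$ is a member.

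Any half of $J_\alpha$ contains $M_\alpha$ jobs that fit $\alpha$, which suffices for this member to reach its quota. These quotas sum to at least $M/768$. By Lemma 9(iii), the total score is at least $M/4608$. The expected number of offers is therefore at least $M/(16\cdot4608)\ge\delta M$.

*Top-$k$ norms.* If $\phi=\operatorname{Top}_k$, one application of Lemma 9 suffices. Let $t=\Lambda/k$ and $\mathcal H=\{2^at:0\le a\le\lceil\log k\rceil\}$, with costs
$$c_\ell=\frac1{2m}+\mathbf 1[\ell>t]\,\frac{\ell}{4\Lambda}.$$
The agent takes every offer of $\mathsf{Pack}(\mathcal H,M)$. The bins of level $t$ put load $O(t\log m)$ on each machine, and the other used bins have total level $O(\Lambda\log m)$. This proves (i).

If $\mathsf{opt}\le\Lambda$, fewer than $k$ optimal loads exceed $t$, so these loads sum to at most $\Lambda$. Rounding all optimal loads up to $\mathcal H$ thus gives levels of total cost at most $1$. Lemma 10 now gives (ii). ∎

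### 3.3 Scheduling All Jobs

*Proof of Theorem 2.* The algorithm runs in epochs, each with its own guess $\Lambda$.

**One epoch.** Let $\lambda=1-\delta/2$ and $M_t=\lceil n\lambda^t\rceil$ for $t\ge0$. Every job first goes to stage $0$. A job declined at stage $t$ goes immediately to stage $t+1$. Stage $t$ cuts the jobs it receives into consecutive blocks of $M_t$ jobs and starts a fresh $\mathsf{Agent}(M_t)$ for each block.

Suppose that $\mathsf{opt}\le\Lambda$, and consider this process with no limit on the number of agents. Let $N_t$ be the number of jobs that reach stage $t$. The input of stage $t$ is independent of that stage's coins, and at most $M_t-1\le n\lambda^t$ of its jobs lie in an incomplete block. Lemma 11(ii) gives
$$\mathbb EN_{t+1}\le(1-\delta)\,\mathbb EN_t+\delta n\lambda^t .$$
By induction, $\mathbb EN_t\le2n\lambda^t$. Stage $t$ starts $\lceil N_t/M_t\rceil$ agents, so the expected total number of agents is at most
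$$\Gamma:=\sum_{t\ge0}\min\{3,\,2n\lambda^t\}=O(\log n).$$

We end the epoch if it is about to exceed $4\Gamma$ agents. We then double $\Lambda$ and start a new epoch with the current job. By Lemma 11(i), an epoch costs at most $4\Gamma\beta\Lambda$. By Markov's inequality, an epoch with $\Lambda\ge\mathsf{opt}$ is ended with probability at most $1/4$, conditioned on all earlier epochs.

**Putting it all together.** The first guess is $\Lambda_0=\min_i\psi_i(p_{i1}\mathbf 1_1)$, which is at most $\mathsf{opt}$. The guesses below $\mathsf{opt}$ sum to at most $2\,\mathsf{opt}$. The remaining guesses have expected sum at most
$$2\,\mathsf{opt}\sum_{s\ge0}2^s4^{-s}=4\,\mathsf{opt}.$$
The expected cost is thus at most $24\Gamma\beta\cdot\mathsf{opt}$. Lemmas 7 and 11 give the three claimed ratios.

Each epoch takes polynomial time. The expected number of epochs is $\log(\mathsf{opt}/\Lambda_0)+O(1)$, which is polynomial in the input length. ∎

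## 4 The Selection Lemma

We now prove Lemma 9. Let $D=|E|+1$.

**The scores.** Let $z_e$ be the total score that member $e$ has given so far. Its *weight* is
$$x_e=\min\{1,\;D^{2z_e/q_e-1}\}.$$
Once our own total score has reached $Q$, we give every further job score $0$ and make no offer.

Until then, we process a job as follows. Set $S=0$ and go through the members with $z_e<q_e$ in a fixed order. For each such member $e$:

1. Forward the job to $e$ and obtain its score $a_e$.
2. Update $z_e$ and $x_e$.
3. Add $a_ex_e$ to $S$, using the updated weight, and stop if $S\ge1$.

Our score for the job is $\min\{1,S\}$. All of this is deterministic, and property (i) holds by construction.

Let $V$ be our total score. Then $V\le Q+1$. Since $S<2$ for every job,
$$\sum_{\text{jobs}}S\le2V.\tag{3}$$

**The fractional cost.** Initially $\sum_ec_ex_e\le1$. An update multiplies $x_e$ by at most $D^{2a_e/q_e}$. In terms of the new weight, it therefore raises $c_ex_e$ by at most
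$$c_ex_e\big(1-D^{-2a_e/q_e}\big)\le2\gamma\ln D\cdot a_ex_e .$$
By (3), at all times
$$\sum_ec_ex_e\le W:=1+4\gamma(Q+1)\ln D.\tag{4}$$

**The total score.** To prove (iii), we may assume that $V<Q$ at the end, so that every job was processed.

If $e\in E^\star$ reaches its quota, then it gives total score at least $q_e/2$ in steps after which $x_e=1$. By (3), the quotas of these members sum to at most $4V$.

If $e\in E^\star$ does not reach its quota, then it received fewer than half of the jobs in $J_e$. For each of the other jobs in $J_e$, we stopped with $S\ge1$ before reaching $e$, so our score for that job was $1$. The sets $J_e$ are disjoint and $|J_e|\ge q_e$, so the quotas of these members sum to at most $2V$.

Hence $\sum_{e\in E^\star}q_e\le6V$, which proves (iii).

**The offers.** At the start, draw independent uniform thresholds $\theta_e\in[0,1]$. Member $e$ is *open* when $\theta_e\le x_e$. After processing a job, call $e$ *successful* if it is open and has just made an offer for this job. If some member is successful and the open members have total cost at most $2W+1$, we copy the offer of the first successful member.

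Weights never decrease, so all used members are open at the time of our last offer. Their total cost is therefore at most $2W+1$, which proves (ii).

It remains to bound the probability of an offer. The input of each member is deterministic, so the members succeed independently. A member that received the job succeeds with probability at least $\pi a_ex_e$. Some member therefore succeeds with probability at least
$$1-\exp(-\pi S)\ge\tfrac\pi2\min\{1,S\}.$$

Condition on $e$ being the first successful member. A later member $f$ is still open with probability $x_f$. An earlier member $f$ is open with probability at most $x_f$, because success implies being open. By (4) and Markov's inequality, the open members other than $e$ cost at most $2W$ with probability at least $1/2$. Since $c_e\le1$, we make an offer in that event.

The probability of an offer is thus at least $\frac\pi4\min\{1,S\}$. ∎

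## 5 The Lower Bound

Let $(U,\mathcal S,k)$ be a set cover instance in which $\mathcal S$ covers $U$ and $k\le|\mathcal S|$. Let $N\ge|U|+|\mathcal S|$ be large, and let $g=O(\log N)$ be a positive integer. Put
$$h=\lceil\log N\rceil,\qquad R=gh,\qquad Q=(R+2)T,$$
where $T$ is the largest integer for which $Q^{2T^3}\le N$. Then $T=\Theta((\log N/\log\log N)^{1/3})$.

We build a random online instance. Its optimum is $O(T)$ if $k$ sets cover $U$. If every cover needs at least $gk$ sets, every online algorithm pays $\Omega(T^2R)$ in expectation.

### 5.1 The Instance

**The code.** A *scale* is an element of $[T]^3$. We number the scales $1,\dots,T^3$ and identify each scale with its number. For each binary string $w$ of length $s\in[T]$ we choose a function $f_w:[T]\to[T]$ and set
$$C_w=\{(s,i,f_w(i)):i\in[T]\}.$$
For $\omega\in\{0,1\}^T$, with $\bar\omega_s=1-\omega_s$, define
$$F(\omega)=\bigcup_{s\in[T]}C_{\omega_1\cdots\omega_s},\qquad G(\omega)=\bigcup_{s\in[T]}C_{\omega_1\cdots\omega_{s-1}\bar\omega_s}.$$
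Thus $F(\omega)$ collects the scales along the path $\omega$, and $G(\omega)$ collects those of the wrong turns. Both sets have size $T^2$.

**Lemma 12.** *The functions can be chosen, in expected time polynomial in $N$, so that $|F(\omega)\cap G(\omega')|\le7T$ for all $\omega,\omega'$.*

*Proof.* Choose all values $f_w(i)$ independently and uniformly, and fix $\omega,\omega'$. The two strings of length $s$ used in $F(\omega)$ and $G(\omega')$ coincide only if $s$ is the first position where $\omega$ and $\omega'$ differ. That length contributes $T$ common scales.

The other lengths contribute a sum of at most $T^2$ independent Bernoulli variables of mean $1/T$. By Lemma 4, this sum reaches $6T$ with probability at most $2^{-6T}$. There are only $4^T\le N$ pairs, so the choice succeeds with probability at least $1/2$, and we can check it in polynomial time. ∎

**The machines.** There is a machine $(z,x,S,y)$ for every scale $z$, copy $x\in[Q^{2z}]$, set $S\in\mathcal S$ and label $y\in\{0,1\}^h$. A job has size $Q^{-z}$ on this machine if it is *eligible* there, and size $\infty$ otherwise. All inner norms are $\mathcal L_\infty$. A machine of scale $z$ thus has load $Q^{-z}$ as soon as it is *busy*, meaning that it has a job.

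**The outer norm.** Define
$$\tau_z(u)=\frac{\operatorname{Top}_{RkQ^{2z}}(|u|)}{kQ^z},\qquad \phi(u)=\max_{\omega'\in\{0,1\}^T}\ \sum_{z\in G(\omega')}\tau_z(u).$$
This is a symmetric monotone norm, and it can be evaluated in polynomial time.

**The jobs.** Draw $\omega\in\{0,1\}^T$ and $y^1,\dots,y^T\in\{0,1\}^h$ independently and uniformly. The jobs arrive in phases $s=1,\dots,T$, and each phase has steps $t=0,\dots,h-1$. In phase $s$, write $C^b=C_{\omega_1\cdots\omega_{s-1}b}$ for $b\in\{0,1\}$.

Step $t$ of phase $s$ has one job for every pair of triples
$$\big((z_0,x_0,e_0),\,(z_1,x_1,e_1)\big),\qquad z_b\in C^b,\quad x_b\in[Q^{2z_b}],\quad e_b\in U .$$
Call a machine *current* in this step if its label agrees with $y^s$ in the first $t$ bits. The job is eligible exactly on the current machines $(z_b,x_b,S,y)$ with $b\in\{0,1\}$ and $e_b\in S$.

There are at most $N^5$ machines and at most $N^5$ jobs. We add unusable machines and copies of the last job so that $m=n=N^5$. In particular, $RkQ^{2z}\le m$ for every scale $z$.

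### 5.2 Analysis

**Lemma 13.** *If $k$ sets cover $U$, then $\mathsf{opt}\le8T$ for every outcome of the random choices.*

*Proof.* In phase $s$, use the machines $(z,x,S,y^s)$ with $z\in C^{\omega_s}$, $x\in[Q^{2z}]$ and $S$ in the cover. Every job of the phase is eligible on one of them.

The resulting load vector $u$ has at most $kQ^{2z}$ entries equal to $Q^{-z}$ for each $z\in F(\omega)$, and no other nonzero entries. To bound $\tau_z(u)$, consider separately the entries from scale $z$, from scales below $z$ and from scales above $z$. This gives
$$\tau_z(u)\le\mathbf 1[z\in F(\omega)]+\sum_{z'<z}Q^{z'-z}+\frac{RkQ^{2z}\cdot Q^{-z-1}}{kQ^z}\le\mathbf 1[z\in F(\omega)]+\frac{R+2}{Q}.$$
The last term equals $1/T$. By Lemma 12, the sum over any $G(\omega')$ is at most $7T+T$. ∎

**Lemma 14.** *If every cover of $U$ has at least $gk$ sets, then the cost $\Phi$ of any online algorithm satisfies $\mathbb E\min\{\Phi,T^2R\}\ge T^2R/4$.*

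*Proof.* We may assume that the algorithm uses only eligible machines.

**One side is fully covered.** Consider the end of step $t$ of phase $s$. Say that $(z,x,e)$ is *covered* if some busy current machine $(z,x,S,y)$ has $e\in S$. For at least one $b\in\{0,1\}$, all triples with $z\in C^b$ are covered. Otherwise we could take an uncovered triple from each side, and the job formed by these two triples would be unassigned.

Take the least such $b$. For each $z\in C^b$ and each copy $x$, the busy current machines of $(z,x)$ give a cover of $U$, so there are at least $gk$ of them. Mark exactly $gk$ of them by a fixed rule.

**Half of the marked machines are wasted.** A machine marked in step $t$ is *wasted* if its label differs from $y^s$ in bit $t+1$. That bit of $y^s$ is independent of everything the algorithm has seen, so each marked machine is wasted with probability $1/2$. A wasted machine is not current in later steps of the phase, and different phases use disjoint scales. Hence no machine is wasted twice.

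Let $Y_z$ be the number of wasted machines of scale $z$, divided by $kQ^{2z}$. Each step adds at most $g$ to $Y_z$, so $Y_z\le R$. There are thus at most $RkQ^{2z}$ wasted machines of scale $z$, each of load $Q^{-z}$. The final load vector $u$ therefore satisfies $\tau_z(u)\ge Y_z$.

Each step of phase $s$ adds $Tg/2$ in expectation to $\sum_{z\in C^0\cup C^1}Y_z$. Over the $h$ steps,
$$\mathbb E\sum_{z\in C^0\cup C^1}Y_z=TR/2 .$$

**Half of the waste is on the wrong side.** The sets $C^0,C^1$ and their variables $Y_z$ are determined by $\omega_1,\dots,\omega_{s-1}$, the labels $y^1,\dots,y^s$ and the algorithm's coins. They are independent of $\omega_s$. Hence the expected sum over $C^{\bar\omega_s}$ is at least $TR/4$. Summing over the phases gives
$$\mathbb E\sum_{z\in G(\omega)}Y_z\ge T^2R/4 .$$
The sum inside the expectation is at most $\Phi$ and at most $T^2R$, which proves the lemma. ∎

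*Proof of Theorem 1.* For (a), take an instance from Lemma 5, with $N=|U|+|\mathcal S|$ and $g=\lfloor c_0\log N\rfloor$. Suppose that a polynomial-time algorithm has ratio at most $TR/64$ when $m=n=N^5$. Run it on the random instance and let
$$X=\min\{1,\;\Phi/(T^2R)\}.$$
If $k$ sets cover $U$, Lemma 13 gives $\mathbb EX\le1/8$. In the other case, Lemma 14 gives $\mathbb EX\ge1/4$.

Since $X\in[0,1]$, a constant number of independent runs distinguishes the two cases with high constant probability. If the running time is polynomial only in expectation, we truncate the runs. Thus $\mathrm{NP}\subseteq\mathrm{BPP}$. Part (a) follows because
$$TR=\Theta\big(\log^{7/3}n/(\log\log n)^{1/3}\big).$$

For (b), let $U$ have one element, let $\mathcal S=\{U\}$ and $k=g=1$, and let $N$ be arbitrarily large. The hypotheses of Lemmas 13 and 14 now hold simultaneously. Every algorithm therefore has ratio at least
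$$TR/32=\Theta\big(\log^{4/3}n/(\log\log n)^{1/3}\big).$$ ∎

## 6 Conclusion and Future Directions

Online, general symmetric norms are strictly harder than set cover, but by a factor of at most $\tilde O(\sqrt{\log m})$. This extra factor is caused by the outer norm. With a top-$k$ outer norm, arbitrary symmetric inner norms can be handled at the set cover ratio.

The main open question is the exact exponent between $7/3$ and $5/2$. Apart from $\log\log m$ factors, our algorithm loses its extra factor only in Lemma 7, where the outer norm is replaced by fixed linear prices. An improvement might come from prices that change over time. It would also be interesting to know whether the offline ratio can be matched when the jobs arrive in random order.
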